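\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Hs}{\mathcal H}
\newcommand{\An}{\mathcal C}
\newcommand{\Sy}{\mathcal R}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theo}{Theorem}
\newtheorem*{theo*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{deff}{Definition}
\newtheorem{remark}{Remark}

\title[Non-uniform Fourier interpolation]{Non-uniform Fourier interpolation formulas for the Schwartz class in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We expand every Schwartz function on $\R^d$ in terms of its values on a set $\Lambda$ and the values of its Fourier transform on a set $M$. The sets need no structure. They only have to satisfy a gap condition, with a constant that is optimal in every dimension. The building blocks are Schwartz functions and the expansion converges in the Schwartz topology.

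On the line this answers a question of Kulikov, Nazarov and Sodin, and their gap condition can be weakened to a density condition. In higher dimensions we also find the exact threshold for stable reconstruction from the deformed lattices introduced by Adve.

The main tool is Beurling's balayage, which we use to move a lattice expansion to the given nodes one scale at a time.
\end{abstract}

\maketitle

\section{Introduction}

A bandlimited function can be recovered from its samples on any sufficiently dense set. Radchenko and Viazovska \cite{RV} discovered that the restriction on the spectrum can be dropped if the Fourier transform is sampled as well. They obtained a \emph{Fourier interpolation formula},
\begin{align}\label{eq_formula}
f=\sum_{\lambda\in\Lambda}f(\lambda)\,a_\lambda+\sum_{\mu\in M}\hat f(\mu)\,b_\mu,
\end{align}
for even Schwartz functions on the line, with nodes at the square roots of the non-negative integers. Here $\hat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$. Their construction uses modular forms and depends on the arithmetic of the nodes.

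After work of Ramos and Sousa \cite{RS}, Kulikov, Nazarov and Sodin \cite{KNS} showed that arithmetic is not needed. Fix, for the whole article, $1<p,q<\infty$ with $1/p+1/q=1$. They consider increasing real sequences, unbounded in both directions, that are \emph{supercritical},
\begin{align}\label{eq_kns}
\limsup_{|j|\to\infty}|\lambda_j|^{p-1}(\lambda_{j+1}-\lambda_j)<\tfrac12,
\qquad
\limsup_{|j|\to\infty}|\mu_j|^{q-1}(\mu_{j+1}-\mu_j)<\tfrac12 .
\end{align}
They prove a frame inequality in each space of a scale $\Hs_s$ of Sobolev-type spaces, whose intersection is the Schwartz class $\Sch$. Hilbert space arguments then give Eq.~\eqref{eq_formula}, with functions $a_\lambda,b_\mu$ that depend on $s$. They leave open whether there is a formula that converges in $\Sch$ \cite[Section 2.2]{KNS}. Cassese and Ramos \cite{CR} gave a positive answer for a subclass of pairs. See \cite{Ly1,Ly2} for further developments on the line.

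The proof in \cite{KNS} applies Wirtinger's inequality between consecutive nodes, and much less is known when $d\geq2$. The first discrete pairs in $\R^d$ on which $f$ and $\hat f$ determine $f$ were constructed in \cite{RSt,Vi}. Adve \cite{Ad} proved uniqueness for unstructured sets whose gaps are smaller than those in Eq.~\eqref{eq_kns} by a positive power of $|x|$ and a small constant. At the critical exponents he treats smooth images of sufficiently fine lattices, such as
\begin{align}\label{eq_adve}
\Lambda_\delta=\{\delta|n|^{1/p-1}n: n\in\Z^d\},\qquad
M_\delta=\{\delta|n|^{1/q-1}n: n\in\Z^d\},
\end{align}
with $\delta$ below an unspecified constant. (The index $n=0$ gives the origin.)

The purpose of this article is to construct formulas that converge in $\Sch$, for unstructured sets, in every dimension, and up to the sharp constant.

\subsection{Overview of the results}
For $\Lambda\subseteq\R^d$ we define the \emph{asymptotic gap},
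\begin{align*}
\rho_p(\Lambda):=\limsup_{|x|\to\infty}|x|^{p-1}\dist(x,\Lambda).
\end{align*}

\begin{theo*}
Let $d\geq1$ and let $\Lambda,M\subseteq\R^d$ be sets such that $\rho_p(\Lambda)$, $\rho_q(M)$ are finite and
\begin{align}\label{eq_gap}
\rho_p(\Lambda)^{1/p}\rho_q(M)^{1/q}<\tfrac14 .
\end{align}
Then there exist $a_\lambda,b_\mu\in\Sch(\R^d)$, non-zero only for indices in discrete subsets of $\Lambda$ and $M$, such that Eq.~\eqref{eq_formula} holds for every $f\in\Sch(\R^d)$. The series converge absolutely in every seminorm of $\Sch(\R^d)$.

For every $d$ and $p$, even uniqueness fails if $1/4$ is replaced by a larger number.
\end{theo*}

Eq.~\eqref{eq_kns} implies Eq.~\eqref{eq_gap}, so the question from \cite{KNS} has a positive answer for all supercritical pairs. We prove a more general statement (Theorem \ref{th_main}), in which one system $\{a_\lambda,b_\mu\}$ gives a stable expansion in all the spaces $\Hs_s$ with $s$ large. It has two further consequences.
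\begin{itemize}
\item On the line, Eq.~\eqref{eq_kns} can be replaced by a condition on lower Beurling densities, which allows arbitrarily large asymptotic gaps (Corollary \ref{coro_density}).
\item For $d\geq2$, the sets in Eq.~\eqref{eq_adve} allow stable reconstruction if and only if $\delta<1/\sqrt2$, whatever $d$ and $p$ are (Theorem \ref{th_adve}).
\end{itemize}

\subsection{Technical overview}
Our starting point is the method of Cabrelli, Molter and Romero \cite{CMR}. They faced a similar problem for wavelets with irregular translations, where a frame inequality gives no dual system that works in a whole scale of spaces. Their solution was to take a bandlimited lattice expansion and sweep it onto the irregular set by Beurling's balayage \cite{Be66}. The balayage coefficients decay fast, so the resulting dual functions are well localized.

We do this on each annulus $|x|\approx R$, with bandwidth slightly larger than $R^{p-1}$, and symmetrically on the Fourier side. Since $f$ is not bandlimited, there is an aliasing error. However, the error at each scale is controlled by the part of $f$ that lives at strictly larger scales. Hence it is small in $\Hs_s$ for large $s$, however bad the balayage constants are, and a Neumann series removes it. The idea of iterating an approximate inverse whose error moves between scales appears in \cite{Ad}. Balayage makes it work up to the critical constant.

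This leaves a compact term, which we remove with a uniqueness theorem. As in \cite{RS,KNS}, we first show that a function with vanishing samples decays very fast. We then show that the rate of decay improves itself, by a convexity argument in the spirit of \cite{CEKPV}. This step replaces the one-variable theory of zeros of entire functions.

\subsection{Organization}
Section \ref{sec_spaces} introduces the spaces and some estimates for cut-offs. Section \ref{sec_bal} defines the admissible sets of nodes and carries out the balayage. Section \ref{sec_uni} proves uniqueness and Section \ref{sec_main} proves the interpolation formula. Section \ref{sec_sharp} shows that the constants are sharp, and Section \ref{sec_ext} lists what remains open.

\section{Fourier-symmetric Sobolev spaces}\label{sec_spaces}

\subsection{Function and sequence spaces}
We write $\norm{\cdot}$ for the norm of $L^2(\R^d)$ and $B_r$ for the closed ball of radius $r$ centered at $0$. The \emph{spectrum} of a function is the support of its Fourier transform. Let $w(x):=\max(1,|x|^p)$ and $\tilde w(\xi):=\max(1,|\xi|^q)$. As in \cite{KNS}, $\Hs_s$ is the Hilbert space with norm
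\begin{align*}
\norm{f}_s^2:=\norm{w^sf}^2+\norm{\tilde w^s\hat f}^2,\qquad (s>0).
\end{align*}
It embeds compactly in $L^2$. The intersection of these spaces is $\Sch$, and their norms define its topology. If $s\geq d$, then $f$ and $\hat f$ are integrable and their point evaluations are continuous on $\Hs_s$.

A set $\Lambda$ is \emph{$p$-separated} if there is $\epsilon>0$ such that distinct points satisfy
\begin{align}\label{eq_sep}
|\lambda-\lambda'|\geq\epsilon\,(1+\max(|\lambda|,|\lambda'|))^{1-p}.
\end{align}
The pair $(\Lambda,M)$ is \emph{separated} if $\Lambda$ is $p$-separated and $M$ is $q$-separated. In that case $h_s$ is the space of pairs of sequences with norm
\begin{align*}
\norm{(c,c')}_{h_s}^2:=\sum_{\lambda\in\Lambda}w(\lambda)^{2s-d/q}|c_\lambda|^2+\sum_{\mu\in M}\tilde w(\mu)^{2s-d/p}|c'_\mu|^2,
\end{align*}
and the \emph{analysis operator} is $\An f:=(f|_\Lambda,\hat f|_M)$.

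We use two standard estimates for a set $\Gamma$ with a bounded number of points in each ball of radius $1/r$,
\begin{align}
\label{eq_pp}
&r^{-d/2}\norm{f|_\Gamma}_{\ell^2}\lesssim\norm{(1+|\xi|/r)^d\hat f},
\\
\label{eq_schur}
&\Bigl\|\sum_{y\in\Gamma}|c_y|(1+r|\cdot-y|)^{-d-1}\Bigr\|\lesssim r^{-d/2}\norm{c}_{\ell^2}.
\end{align}
After rescaling to $r=1$, the first follows from Sobolev's inequality on unit balls and the second from the Cauchy--Schwarz inequality.

\subsection{Cut-offs in space and frequency}
Fix $\gamma>1$, to be specified later, and for $j\geq0$ let
\begin{align*}
R_j:=\gamma^{j/p},\qquad r_j:=\gamma^{j/q}=R_j^{p-1},\qquad\mbox{so that } R_jr_j=\gamma^j.
\end{align*}
Constants may depend on $d,p,\gamma$ and the sets of nodes, but never on the scale. \emph{Dependence on $s$, or on an order $m$ or $N$, is always shown by a subscript.} The size of $f$ beyond scale $j$ is measured by
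\begin{align*}
\tau_j(f):=\norm{(w/\gamma^j)^df}_{L^2(|x|>R_j)}+\norm{(\tilde w/\gamma^j)^d\hat f}_{L^2(|\xi|>r_j)}.
\end{align*}
Summing a geometric series under the integral sign gives
\begin{align}\label{eq_tails}
\sum_{j\geq0}\gamma^{2js}\tau_j(f)^2\lesssim\norm{f}_s^2,\qquad(s\geq d+1).
\end{align}
For $\varphi\in C_c^\infty(\R^d)$ let
\begin{align*}
I_{k,m}(\varphi):=\int_{|\zeta|>r_{k+1}-r_k}|\zeta|^m|\hat\varphi(\zeta)|\,d\zeta.
\end{align*}
If $\varphi=\varphi_0(\cdot/R_k)$ with $\varphi_0$ fixed, then $I_{k,m}(\varphi)\leq C_{m,N}\gamma^{-Nk}$ for every $N$, because $R_k(r_{k+1}-r_k)\approx\gamma^k$.

\begin{lemma}\label{lem_cut}
Let $\varphi\in C_c^\infty(\R^d)$ and $k,m\geq0$.
\begin{itemize}
\item[(a)] If $g\in L^2$ has spectrum in $B_{r_k}$, then
$\norm{|\xi|^m\widehat{\varphi g}}_{L^2(|\xi|>r_{k+1})}\leq C_mI_{k,m}(\varphi)\norm{g}$.
\item[(b)] If $\norm{\partial^\alpha\varphi}_\infty\lesssim r_k^{|\alpha|}$ for $|\alpha|\leq d$, then for $f\in\Hs_d$,
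\begin{align*}
\norm{(|\xi|/r_k)^d\widehat{\varphi f}}_{L^2(|\xi|>r_{k+1})}\lesssim\tau_k(f)+I_{k,d}(\varphi)\norm{f}.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
If $|\xi|>r_{k+1}$ and $|\xi-\zeta|\leq r_k$, then $|\zeta|>r_{k+1}-r_k$ and $|\xi|\lesssim|\zeta|$. So (a) follows from Young's inequality. For (b), write $f=g+g'$, where $\hat g=\hat f\,1_{B_{r_k}}$, and apply (a) to $g$. By Leibniz's rule and Plancherel's theorem,
$\norm{(1+|\xi|/r_k)^d\widehat{\varphi g'}}\lesssim\norm{(1+|\xi|/r_k)^d\widehat{g'}}\lesssim\tau_k(f)$.
\end{proof}

Let $\chi,\tilde\chi:\R^d\to[0,1]$ be smooth radial functions, equal to $1$ on $B_1$ and supported on $B_{R_1}$ and $B_{r_1}$ respectively. Let $X_j$ be multiplication by $\chi(\cdot/R_j)$ and let $Y_j$ be the Fourier multiplier with symbol $\tilde\chi(\cdot/r_j)$. Set
\begin{align*}
P_j:=X_jY_j,\qquad U_j:=(X_{j+1}-X_j)Y_{j+1},\qquad V_j:=X_j(Y_{j+1}-Y_j).
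\end{align*}
Since $P_{j+1}-P_j=U_j+V_j$ and $P_jf\to f$ in $L^2$, for every $J\geq0$,
\begin{align}\label{eq_tele}
f=P_Jf+\sum_{j\geq J}(U_jf+V_jf),\qquad(f\in L^2).
\end{align}

\begin{lemma}\label{lem_syn}
Let $(W_j)$ be one of the sequences $(P_j)$, $(U_j)$, $(V_j)$. For $s\geq1$ and $g_j\in L^2$,
\begin{align*}
\Bigl\|\sum_{j}W_jg_j\Bigr\|_s\leq C\Bigl(\sum_{j}\gamma^{2(j+3)s}\norm{W_jg_j}^2\Bigr)^{1/2}+C_s\sum_{j}\gamma^{-j}\norm{g_j}.
\end{align*}
The series converges in $\Hs_s$ if the right-hand side is finite. In particular, each $P_j$ is bounded from $L^2$ to every $\Hs_s$.
\end{lemma}

\begin{proof}
It suffices to consider finite sums. If $u_j$ vanishes where $w>\gamma^{j+3}$, then by the Cauchy--Schwarz inequality,
\begin{align*}
w^{2s}\Bigl|\sum_ju_j\Bigr|^2\leq(1-\gamma^{-2})^{-1}\sum_j\gamma^{2(j+3)s}|u_j|^2.
\end{align*}
We apply this to $u_j=W_jg_j$ and, with $\tilde w$ in place of $w$, to the restriction of $\widehat{W_jg_j}$ to $B_{r_{j+3}}$. By Lemma \ref{lem_cut}(a) with $k=j+2$ and $m=qs$, the rest of $\widehat{W_jg_j}$ contributes at most $C_s\gamma^{-j}\norm{g_j}$.
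\end{proof}

For $j\geq2$, let $\Omega_j:=\{R_{j-1}<|x|<R_{j+3}\}$ and $\Lambda_j:=\Lambda\cap\Omega_j$. Similarly, let $M_j:=M\cap\{r_{j-1}<|\xi|<r_{j+3}\}$. If $\Lambda$ is $p$-separated, the distances between points of $\Lambda_j$ are $\gtrsim1/r_j$.

\begin{lemma}\label{lem_an}
If $(\Lambda,M)$ is separated and $s\geq d+1$, then $\An:\Hs_s\to h_s$ is bounded.
\end{lemma}

\begin{proof}
The function $\varphi=\chi(\cdot/R_{j+3})-\chi(\cdot/R_{j-2})$ equals $1$ on $\Omega_j$ and vanishes on $B_{R_{j-2}}$. By Eq.~\eqref{eq_pp} and Lemma \ref{lem_cut}(b) with $k=j$,
\begin{align*}
r_j^{-d/2}\norm{f|_{\Lambda_j}}_{\ell^2}\lesssim\norm{(1+|\xi|/r_j)^d\widehat{\varphi f}}\lesssim\tau_{j-2}(f)+C_N\gamma^{-Nj}\norm{f}.
\end{align*}
Since $w\approx\gamma^j$ on $\Lambda_j$, we multiply by $\gamma^{js}$, square, sum, and use Eq.~\eqref{eq_tails}. Only finitely many points of $\Lambda$ are left out. The sum over $M$ is treated in the same way.
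\end{proof}

\section{Balayage at each scale}\label{sec_bal}

\subsection{Admissible pairs}
We say that $\Gamma\subseteq\R^d$ is \emph{$(r,C)$-norming} if $\norm{F}_\infty\leq C\sup_\Gamma|F|$ for every $F\in\Sch$ with spectrum in $B_r$. This is the dual form of balayage for the ball. Bernstein's inequality $\norm{\nabla F}_\infty\leq2\pi r\norm{F}_\infty$ gives the following.

\begin{remark}\label{rem_stab}
If $\Gamma$ is $(r,C)$-norming and each of its points is within distance $1/(4\pi rC)$ of $\Gamma'$, then $\Gamma'$ is $(r,2C)$-norming.
\end{remark}

We quote Beurling's theorem \cite{Be66}, with the constant from \cite[Theorem 4.1]{OU}.

\begin{theo}\label{th_beurling}
If $\rho:=\sup_x\dist(x,\Gamma)$ satisfies $r\rho<1/4$, then $\Gamma$ is $(r,C)$-norming with $C=1/\cos(2\pi r\rho)$.
\end{theo}

\begin{deff}
The \emph{balayage radius} $\beta_p(\Lambda)$ is the supremum of the numbers $r\geq0$ for which there is $C$ such that $\Lambda\cup B_R$ is $(rR^{p-1},C)$-norming for all large $R$. A pair $(\Lambda,M)$ is \emph{admissible} if $\beta_p(\Lambda)$, $\beta_q(M)$ are positive and
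\begin{align*}
\beta_p(\Lambda)^{1/p}\beta_q(M)^{1/q}>1.
\end{align*}
\end{deff}

Let $\sigma_p(x):=|x|^{p-1}x$. For $\Delta\subseteq\R$, the lower Beurling density is
$D^-(\Delta):=\liminf_{L\to\infty}\inf_t\#(\Delta\cap[t,t+L])/L$.

\begin{lemma}\label{lem_radius}
The balayage radius has the following properties.
\begin{itemize}
\item[(a)] $\beta_p(\Lambda)\geq1/(4\rho_p(\Lambda))$.
\item[(b)] If $\beta_p(\Lambda)>r$, then $\Lambda$ has a $p$-separated subset $\Lambda'$ with $\beta_p(\Lambda')\geq r$.
\item[(c)] If $d=1$ and $\Delta$ is uniformly discrete, then $\beta_p(\sigma_p^{-1}(\Delta))\geq pD^-(\Delta)/2$.
\item[(d)] If $\Delta=t\Z^d$ with $t>0$, then $\beta_p(\sigma_p^{-1}(\Delta))\geq1/(2t)$.
\end{itemize}
The sets $\sigma_p^{-1}(\Delta)$ in (c) and (d) are $p$-separated.
\end{lemma}

\begin{proof}
Every point of $\R^d$ is within distance $(\rho_p(\Lambda)+o(1))R^{1-p}$ of $\Lambda\cup B_R$, so (a) follows from Theorem \ref{th_beurling}. For (b), let $\Lambda'$ be a maximal subset satisfying Eq.~\eqref{eq_sep}. Every point of $\Lambda\cup B_R$ is within distance $\epsilon R^{1-p}$ of $\Lambda'\cup B_R$, and Remark \ref{rem_stab} applies if $\epsilon$ is small.

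For (c) and (d) we use Beurling's method of weak limits \cite{Be89}. Let $\Lambda=\sigma_p^{-1}(\Delta)$. It is $p$-separated because the derivative of $\sigma_p$ has norm $p|x|^{p-1}$. Let $r>\beta_p(\Lambda)$. There are $\varrho_n\to\infty$, functions $F_n\in\Sch$ with spectrum in $B_{r\varrho_n^{p-1}}$ and points $x_n$ such that
\begin{align*}
\norm{F_n}_\infty=|F_n(x_n)|=1,\qquad |F_n|<1/n\mbox{ on }\Lambda\cup B_{\varrho_n}.
\end{align*}
Then $|x_n|>\varrho_n$, so $G_n(y):=F_n(x_n+|x_n|^{1-p}y)$ has spectrum in $B_r$. Along a subsequence, $G_n$ converges locally uniformly to a bounded function $G\neq0$ with spectrum in $B_r$, the vectors $x_n/|x_n|$ converge to some $e$, and the sets $\Delta-\sigma_p(x_n)$ converge locally to a set $\Delta'$. Let $T:=I+(p-1)ee^t$ be the derivative of $\sigma_p$ at $e$. By homogeneity,
\begin{align*}
|x_n|^{p-1}\bigl(\sigma_p^{-1}(\sigma_p(x_n)+z)-x_n\bigr)\longrightarrow T^{-1}z,
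\end{align*}
locally uniformly in $z$. Hence $G\circ T^{-1}$ vanishes on $\Delta'$, and its spectrum lies in $T^{-1}B_r$.

In case (c), $T^{-1}B_r=[-r/p,r/p]$ and Jensen's formula gives $D^-(\Delta)\leq D^-(\Delta')\leq2r/p$. In case (d), $\Delta'$ is a translate of $t\Z^d$ and $T^{-1}B_r\subseteq B_r$, so the sampling theorem forces $r\geq1/(2t)$.
\end{proof}

Dilations preserve separation and the spaces $\Hs_s$, $h_s$, while $\beta_p(t\Lambda)=t^{-p}\beta_p(\Lambda)$ and $\beta_q(t^{-1}M)=t^q\beta_q(M)$. So, until the end of Section \ref{sec_main}, we assume without loss of generality that admissible pairs are normalized by
\begin{align}\label{eq_norm}
\beta_p(\Lambda),\ \beta_q(M)>\kappa>1,\qquad\mbox{and we take }\gamma:=\kappa^{1/5}.
\end{align}
Then for large $j$ the set $\Lambda\cup B_{R_{j-1}}$ is $(\kappa r_{j-1},C)$-norming, and $\kappa r_{j-1}/r_{j+4}$ is a constant greater than $1$. The symmetric statements hold for $M$.

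\subsection{Sweeping a lattice expansion}
The next lemma is the construction of dual functions from \cite{CMR}, together with an estimate for functions that are not bandlimited.

\begin{lemma}\label{lem_bal}
Let $0<a<b$ and $r>0$. Let $\Gamma$ be $(br,C_0)$-norming, with at most $n$ points in each ball of radius $1/r$. Then there are functions $\psi_y$, $y\in\Gamma$, such that
\begin{align}
\label{eq_mol}
&|\psi_y(x)|\leq C_N(1+r|x-y|)^{-N},\quad\mbox{for all }N,
\\
\label{eq_alias}
&\Bigl\|f-\sum_{y\in\Gamma}f(y)\psi_y\Bigr\|\leq C\norm{(|\xi|/r)^d\hat f}_{L^2(|\xi|>ar)},\qquad(f\in\Hs_d).
\end{align}
The constants depend only on $a,b,C_0,n,d$ (and $N$).
\end{lemma}

\begin{proof}
By dilation we assume $r=1$. The Hahn--Banach theorem in $c_0(\Gamma)$ gives, for each $k\in\R^d$, numbers $c_{y,k}$ with $\sum_y|c_{y,k}|\leq C_0$ such that $F(k)=\sum_yc_{y,k}F(y)$ for all $F\in\Sch$ with spectrum in $B_b$. Fix $u\in\Sch$ with $u(0)=1$ and spectrum in $B_{b-a}$. If $F\in L^2$ has spectrum in $B_a$, then $F\,u(\cdot-k)$ belongs to $\Sch$ and has spectrum in $B_b$. Therefore
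\begin{align*}
F(k)=\sum_{y\in\Gamma}c_{y,k}\,u(y-k)F(y).
\end{align*}
Let $L:=(4a)^{-1}\Z^d$. There is $\phi\in\Sch$ such that all these functions satisfy $F=\sum_{k\in L}F(k)\phi(\cdot-k)$. Define
\begin{align*}
\psi_y:=\sum_{k\in L}c_{y,k}\,u(y-k)\,\phi(\cdot-k).
\end{align*}
The decay of $u$ and $\phi$ gives Eq.~\eqref{eq_mol}. Since $F$ is bounded, the double series converges absolutely and $F=\sum_yF(y)\psi_y$. Hence the left-hand side of Eq.~\eqref{eq_alias} does not change if $\hat f$ is replaced by its restriction to $\{|\xi|>a\}$. The estimate now follows from Eqs.~\eqref{eq_pp} and \eqref{eq_schur}.
\end{proof}

\begin{lemma}\label{lem_local}
Let $(\Lambda,M)$ be separated and satisfy Eq.~\eqref{eq_norm}. For all large $j$ there is a linear map $E_j:\ell^2(\Lambda_j)\to L^2$ of norm $\lesssim r_j^{-d/2}$ such that, for $f\in\Hs_d$, the error $g_j:=f-E_j(f|_{\Lambda_j})$ satisfies
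\begin{align*}
\norm{g_j}\lesssim\norm{f}_d,\qquad
\norm{U_jg_j}\leq C\tau_{j+4}(f)+C_N\gamma^{-Nj}\norm{f}_d .
\end{align*}
Likewise, there is $\tilde E_j:\ell^2(M_j)\to L^2$ of norm $\lesssim R_j^{-d/2}$ such that $\tilde g_j:=f-\tilde E_j(\hat f|_{M_j})$ and $V_j\tilde g_j$ satisfy the same two estimates.
\end{lemma}

\begin{proof}
Let $Z_j$ be a maximal subset of $\R^d\setminus\Omega_j$ with mutual distances at least $\epsilon/r_j$. If the constant $\epsilon$ is small, Remark \ref{rem_stab} shows that $\Lambda_j\cup Z_j$ is $(\kappa r_{j-1},2C)$-norming. Apply Lemma \ref{lem_bal} to this set, with $r=r_j$ and $ar=r_{j+4}$, and let $E_jc:=\sum_{\lambda\in\Lambda_j}c_\lambda\psi_\lambda$. The bounds on $E_j$ and $\norm{g_j}$ follow from Eqs.~\eqref{eq_pp} and \eqref{eq_schur}. By Eq.~\eqref{eq_alias},
\begin{align*}
\Bigl\|g_j-\sum_{y\in Z_j}f(y)\psi_y\Bigr\|\lesssim\tau_{j+4}(f).
\end{align*}
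The functions $Y_{j+1}\psi_y$ also satisfy Eq.~\eqref{eq_mol}. The operator $X_{j+1}-X_j$ multiplies by a function supported on $\{R_j\leq|x|\leq R_{j+2}\}$, where $r_j|x-y|\gtrsim\gamma^j$ for all $y\in Z_j$. Thus
\begin{align*}
|U_j\psi_y(x)|\leq C_N\gamma^{-Nj}(1+r_j|x-y|)^{-d-1},\qquad(y\in Z_j).
\end{align*}
By Eqs.~\eqref{eq_pp} and \eqref{eq_schur}, the nodes in $Z_j$ contribute at most $C_N\gamma^{-Nj}\norm{f}_d$ to $\norm{U_jg_j}$. This proves the first part.

For the second part we apply the same construction to $\hat f$ and $M$, and take inverse Fourier transforms. The annular cut-off is now $Y_{j+1}-Y_j$, and the remaining factor $X_j$ is a contraction.
\end{proof}

\section{Uniqueness on admissible pairs}\label{sec_uni}

\begin{theo}\label{th_uni}
Let $(\Lambda,M)$ be admissible. If $s$ is large enough, then the only $f\in\Hs_s$ with $f|_\Lambda=0$ and $\hat f|_M=0$ is $f=0$.
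\end{theo}

We say that $f$ has \emph{decay rate $c>0$} if, for some $A<\infty$,
\begin{align*}
|f(x)|\leq Ae^{-2\pi c|x|^p},\qquad|\hat f(\xi)|\leq Ae^{-2\pi c|\xi|^q}.
\end{align*}
The proof consists of two lemmas, in which we assume Eq.~\eqref{eq_norm}.

\begin{lemma}\label{lem_decay}
If $s$ is large enough, every $f\in\Hs_s$ with $f|_\Lambda=0$ and $\hat f|_M=0$ has a positive decay rate.
\end{lemma}

\begin{proof}
We use the classical cut-offs obtained by repeated convolution \cite[Section 1.4]{HoI}. Let $u$ be a smooth probability density supported on $B_1$, and let $u_\ell:=\ell^{-d}u(\cdot/\ell)$. Take $\ell:=A/r_j$, with a constant $A$ so large that $|\widehat{u_\ell}(\zeta)|\leq1/2$ for $|\zeta|>r_{j+2}-r_{j+1}$. For large $j$, let
\begin{align*}
n:=\lfloor(R_j-R_{j-1})/(2\ell)\rfloor\approx\gamma^j,
\end{align*}
and let $\varphi$ be the convolution of the indicator of $B_{(R_{j-1}+R_j)/2}$ with $n$ copies of $u_\ell$. Then $\varphi=1$ on $B_{R_{j-1}}$, $\varphi=0$ outside $B_{R_j}$, and $\norm{\partial^\alpha\varphi}_\infty\lesssim r_j^{|\alpha|}$ for $|\alpha|\leq d$. Moreover, for some $c_0>0$,
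\begin{align*}
I_{j+1,d}(\varphi)\lesssim R_j^d\,2^{-n}\int|\zeta|^d|\widehat{u_\ell}(\zeta)|\,d\zeta\lesssim e^{-c_0\gamma^j}.
\end{align*}

The function $g:=(1-\varphi)f$ vanishes on $\Lambda\cup B_{R_{j-1}}$. Let $\Gamma$ be a maximal subset of this set with mutual distances at least $\epsilon/r_j$, where $\epsilon$ is a small constant. By Remark \ref{rem_stab}, Lemma \ref{lem_bal} applies to $\Gamma$. Together with Lemma \ref{lem_cut}(b) it gives
\begin{align*}
\norm{f}_{L^2(|x|>R_j)}\leq\norm{g}\lesssim\norm{(|\xi|/r_j)^d\hat g}_{L^2(|\xi|>r_{j+2})}\lesssim\tau_{j+1}(f)+e^{-c_0\gamma^j}\norm{f}.
\end{align*}
Adding the symmetric estimate, we see that $t_j:=\norm{f}_{L^2(|x|>R_j)}+\norm{\hat f}_{L^2(|\xi|>r_j)}$ satisfies, for large $j$,
\begin{align*}
t_j\leq C\sum_{l>j}\gamma^{d(l-j)}t_l+Ce^{-c_0\gamma^j}\norm{f},
\end{align*}
with $C$ independent of $f$. Let $s$ be so large that $C\sum_{m\geq1}\gamma^{(d-s)m}\leq1/2$. The numbers $m_j:=\sup_{l\geq j}\gamma^{sl}t_l$ are finite because $f\in\Hs_s$, and
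\begin{align*}
m_j\leq\tfrac12m_j+C\norm{f}\sup_{l\geq j}\gamma^{sl}e^{-c_0\gamma^l}.
\end{align*}
Hence $t_j=O(e^{-c_0\gamma^j/2})$. In particular $f$ is bounded and Lipschitz, so $|f(x)|^{d+2}$ is at most a constant multiple of $\int_{|y-x|\leq1}|f(y)|^2dy$. The same holds for $\hat f$, and the pointwise bounds follow.
\end{proof}

\begin{lemma}\label{lem_improve}
There is $\varepsilon>0$, depending only on $p$ and $\kappa$, with the following property. If $f|_\Lambda=0$, $\hat f|_M=0$ and $f$ has decay rate $c$, then $f$ has decay rate $(1+\varepsilon)c$.
\end{lemma}

\begin{proof}
In this proof implicit constants may depend on $f$ and $c$. The function $\hat f$ is entire. For $\xi,a,v\in\R^d$ consider
\begin{align*}
G(z):=\hat f(\xi+za)\exp\bigl(2\pi[(1+iz)\,v\cdot\xi+(z+iz^2/2)\,v\cdot a]\bigr).
\end{align*}
Then $|G(t+iy)|=|\hat f(\xi+ta+iya)|\,e^{2\pi(1-y)v\cdot(\xi+ta)}$. On the strip $0\leq y\leq1$ this grows at most exponentially, and it is bounded on the boundary. The three lines theorem at $z=i(1-\theta)$, $0<\theta<1$, gives
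\begin{align}\label{eq_three}
|\hat f(\xi+i(1-\theta)a)|\leq e^{-2\pi\theta v\cdot\xi}
\Bigl(\sup_\eta e^{2\pi v\cdot\eta}|\hat f(\eta)|\Bigr)^{\theta}
\Bigl(\int e^{2\pi a\cdot x}|f(x)|\,dx\Bigr)^{1-\theta}.
\end{align}

Fix $x_0$ with $R:=|x_0|$ large. Let $u:=cpR^{p-2}x_0$ and $g(x):=e^{2\pi u\cdot x}f(x)$. Then $g$ vanishes on $\Lambda$ and $\hat g(\xi)=\hat f(\xi+iu)$. Choose $0<\omega<1$ with $\kappa_1:=\kappa\omega^{p-1}>1$, and let $r:=\kappa(\omega R)^{p-1}$, so that $r^q=\kappa_1^qR^p$.

Since $pt-t^p$ increases on $[0,1]$,
\begin{align}\label{eq_inner}
\sup_{B_{\omega R}}|g|\lesssim\exp\bigl(2\pi cR^p[p\omega-\omega^p]\bigr).
\end{align}
For $|\xi|>r$ we use Eq.~\eqref{eq_three} with $a:=u/(1-\theta)$ and $v:=cqr^{q-1}\xi/|\xi|$. We have
\begin{align*}
\sup_x(a\cdot x-c|x|^p)=c(p-1)(1-\theta)^{-q}R^p,\qquad
\sup_\eta(v\cdot\eta-c|\eta|^q)=c(q-1)r^q,
\end{align*}
and $v\cdot\xi=cqr^q+|v|(|\xi|-r)$. The integration in $x$ costs a factor $O(R^d)$, and integrating over $|\xi|>r$ costs a factor $O(r^d)$. Hence
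\begin{align}\label{eq_outer}
\int_{|\xi|>r}|\hat g|\lesssim R^{pd}\exp\bigl(2\pi cR^p[(p-1)(1-\theta)^{1-q}-\theta\kappa_1^q]\bigr).
\end{align}
At $\theta=0$ the last bracket equals $p-1$, and its derivative is
\begin{align*}
(p-1)(q-1)-\kappa_1^q=1-\kappa_1^q<0.
\end{align*}
So we can fix $\theta$ and $\varepsilon>0$, depending only on $p$ and $\kappa$, such that the brackets in Eqs.~\eqref{eq_inner} and \eqref{eq_outer} are at most $p-1-2\varepsilon$.

Take $\kappa<\kappa'<\beta_p(\Lambda)$. Multiplying $\hat g$ by a smooth cut-off gives $F\in\Sch$ with spectrum in $B_{\kappa'(\omega R)^{p-1}}$ and $\norm{g-F}_\infty\leq\int_{|\xi|>r}|\hat g|$. Since $\Lambda\cup B_{\omega R}$ is norming for such functions,
\begin{align*}
|g(x_0)|\lesssim\sup_{B_{\omega R}}|g|+\int_{|\xi|>r}|\hat g|\lesssim R^{pd}e^{2\pi c(p-1-2\varepsilon)R^p}.
\end{align*}
As $u\cdot x_0=cpR^p$, we get $|f(x_0)|\lesssim e^{-2\pi c(1+\varepsilon)R^p}$. The same argument applies to $\hat f$, and we keep the smaller $\varepsilon$.
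\end{proof}

\begin{proof}[Proof of Theorem \ref{th_uni}]
By Lemma \ref{lem_decay} and repeated use of Lemma \ref{lem_improve}, $f$ has decay rate $1$. Since $|x||\xi|\leq|x|^p/p+|\xi|^q/q$,
\begin{align*}
\iint|f(x)||\hat f(\xi)|e^{2\pi|x\cdot\xi|}\,dx\,d\xi<\infty.
\end{align*}
By the Beurling--H\"ormander theorem (\cite{Ho}, and \cite{BDJ} for $d>1$), the only $f\in L^2(\R^d)$ with this property is $f=0$.
\end{proof}

\section{The interpolation formula in the Schwartz class}\label{sec_main}

\begin{theo}\label{th_main}
Let $(\Lambda,M)$ be a separated admissible pair in $\R^d$. Then there exist $s_0>0$ and functions $a_\lambda,b_\mu\in\Sch(\R^d)$ such that the following hold for every $s\geq s_0$.
\begin{itemize}
\item[(a)] The analysis operator $\An:\Hs_s\to h_s$ and the synthesis operator
\begin{align*}
\Sy:h_s\to\Hs_s,\qquad\Sy(c,c'):=\sum_{\lambda\in\Lambda}c_\lambda a_\lambda+\sum_{\mu\in M}c'_\mu b_\mu,
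\end{align*}
are bounded.
\item[(b)] Eq.~\eqref{eq_formula} holds for every $f\in\Hs_s$, with unconditional convergence in $\Hs_s$. For $f\in\Sch$, the series converge absolutely in every seminorm of $\Sch$.
\item[(c)] $C_s^{-1}\norm{f}_s\leq\norm{\An f}_{h_s}\leq C_s\norm{f}_s$ for all $f\in\Hs_s$.
\end{itemize}
\end{theo}

\begin{remark}
By duality, every tempered distribution $T$ has the weakly convergent decomposition
$T=\sum_\lambda T(a_\lambda)\delta_\lambda+\sum_\mu T(b_\mu)e^{-2\pi i\mu\cdot x}$, with coefficients of polynomial growth.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th_main}]
Assume Eq.~\eqref{eq_norm} and let $s\geq d+1$. By Lemma \ref{lem_an}, $\An$ is bounded. For large $J$, with the notation of Lemma \ref{lem_local}, define
\begin{align*}
E(c,c'):=\sum_{j\geq J}\bigl(U_jE_j(c|_{\Lambda_j})+V_j\tilde E_j(c'|_{M_j})\bigr),
\qquad
Kf:=\sum_{j\geq J}(U_jg_j+V_j\tilde g_j).
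\end{align*}
Each node belongs to at most four of the sets $\Lambda_j$, or $M_j$. So Lemmas \ref{lem_syn} and \ref{lem_local} show that $E:h_s\to\Hs_s$ is bounded. The same lemmas, with $N=s+1$, and Eq.~\eqref{eq_tails} give
\begin{align}\label{eq_K}
\begin{aligned}
\norm{Kf}_s&\leq C\Bigl(\sum_{j\geq J}\gamma^{2(j+3)s}\tau_{j+4}(f)^2\Bigr)^{1/2}+C_s\gamma^{-J}\norm{f}_d
\\
&\leq C'\gamma^{-s}\norm{f}_s+C_s\gamma^{-J}\norm{f}_d .
\end{aligned}
\end{align}
Here $C'$ does not depend on $s$ or $J$, and $C_s$ does not depend on $J$. By Eq.~\eqref{eq_tele},
\begin{align*}
I=P_J+E\An+K\quad\mbox{on }\Hs_s.
\end{align*}
Choose $s_0\geq d+1$ so that $C'\gamma^{-s_0}\leq1/4$ and Theorem \ref{th_uni} holds in $\Hs_{s_0}$. Then fix $J$ with $C_{s_0}\gamma^{-J}\leq1/4$.

We now approximate $P_J$ using finitely many samples. The embedding of $\Hs_{s_0}$ in $L^2$ is compact. So for each $\epsilon>0$ there are finitely many functionals $\ell_i\in\Hs_{s_0}^*$ and functions $v_i\in L^2$ with
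\begin{align*}
\Bigl\|f-\sum_i\ell_i(f)v_i\Bigr\|\leq\epsilon\norm{f}_{s_0}.
\end{align*}
By Theorem \ref{th_uni}, the functionals $f\mapsto f(\lambda)$ and $f\mapsto\hat f(\mu)$ span a dense subspace of $\Hs_{s_0}^*$. Hence we may take each $\ell_i$ to be a finite combination of them. Then $\sum_i\ell_i(f)P_Jv_i=F\An f$, where $F$ is a linear map that depends on finitely many coordinates and takes values in $\Sch$. For every $s$,
\begin{align*}
\norm{(P_J-F\An)f}_s\leq\epsilon\norm{P_J}_{L^2\to\Hs_s}\norm{f}_{s_0}.
\end{align*}
We fix $\epsilon$ so that $\epsilon\norm{P_J}_{L^2\to\Hs_{s_0}}\leq1/4$.

Let $Q:=I-(E+F)\An=K+(P_J-F\An)$. By Eq.~\eqref{eq_K},
\begin{align*}
\norm{Qf}_{s_0}\leq\tfrac34\norm{f}_{s_0},\qquad
\norm{Qf}_s\leq\tfrac14\norm{f}_s+C_s\norm{f}_{s_0},\qquad(s\geq s_0).
\end{align*}
By induction on $n$,
\begin{align}\label{eq_iter}
\norm{Q^nf}_s\leq(3/4)^n\norm{f}_s+C_s\,n\,(3/4)^{n-1}\norm{f}_{s_0}.
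\end{align}
Thus the Neumann series of $Q$ converges on every $\Hs_s$ with $s\geq s_0$. The operator
\begin{align*}
\Sy:=\sum_{n\geq0}Q^n(E+F)
\end{align*}
does not depend on $s$, is bounded from $h_s$ to $\Hs_s$, and satisfies $\Sy\An=I$.

Let $a_\lambda$ and $b_\mu$ be the images under $\Sy$ of the unit sequences. They belong to every $\Hs_s$ and hence to $\Sch$. The unit sequences form an orthogonal basis of $h_s$, so we obtain (a), (c) and the first part of (b). Finally, $\norm{a_\lambda}_s\leq C_sw(\lambda)^s$ and $\norm{b_\mu}_s\leq C_s\tilde w(\mu)^s$, and the number of nodes in $B_R$ grows at most polynomially. This gives absolute convergence for $f\in\Sch$.
\end{proof}

\begin{coro}\label{coro_gap}
If $\rho_p(\Lambda)$ and $\rho_q(M)$ are finite and satisfy Eq.~\eqref{eq_gap}, then Theorem \ref{th_main} applies to suitable subsets of $\Lambda$ and $M$. It applies to the sets themselves if the pair is separated.
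\end{coro}

\begin{proof}
Use Lemma \ref{lem_radius}(a) and (b).
\end{proof}

Taking $a_\lambda=0$ and $b_\mu=0$ at the discarded nodes proves the first assertion of the theorem in the Introduction.

\begin{coro}\label{coro_density}
Let $\Delta,\Delta'\subseteq\R$ be uniformly discrete sets with
\begin{align*}
(pD^-(\Delta))^{1/p}\,(qD^-(\Delta'))^{1/q}>2.
\end{align*}
Then Theorem \ref{th_main} applies to $\Lambda=\{\sgn(t)|t|^{1/p}:t\in\Delta\}$ and $M=\{\sgn(t)|t|^{1/q}:t\in\Delta'\}$.
\end{coro}

\begin{proof}
Use Lemma \ref{lem_radius}(c).
\end{proof}

\section{Sharpness of the constants}\label{sec_sharp}

\subsection{Functions that vanish on spheres}
For $d=1$ the existence of the functions below follows from \cite[Theorem 1]{KNS}. Our proof uses alternating corrections, as in \cite{Ad}.

\begin{theo}\label{th_spheres}
Let $d\geq1$ and $0<\kappa<1$. Let $\Sigma_p:=\{x\in\R^d:2\kappa|x|^p/p\in\Z\}$ and define $\Sigma_q$ similarly. There is a non-zero $f\in\Sch(\R^d)$ such that, outside some ball, $f$ vanishes on $\Sigma_p$ and $\hat f$ vanishes on $\Sigma_q$.
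\end{theo}

\begin{remark}
We have $\rho_p(\Sigma_p)=\rho_q(\Sigma_q)=1/(4\kappa)$. These values do not change if we remove a ball or pass to sufficiently fine discrete subsets. This proves the second assertion of the theorem in the Introduction. The case $d=1$ shows that the constant in Corollary \ref{coro_density} is also optimal.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th_spheres}]
Take $\gamma:=\kappa^{-1/2}$, $\phi(x):=2\kappa|x|^p/p$ and $\eta_j:=\chi(\cdot/R_{j+1})-\chi(\cdot/R_j)$. For radial $f\in\Sch$, let $f_n$ be its value on the sphere $\{\phi=n\}$. Let $\mathcal N_j$ be the set of those $n$ for which this sphere has radius in $[R_j,R_{j+2}]$. Define
\begin{align*}
L_jf:=\eta_j\sum_{n\in\mathcal N_j}f_n\frac{\sin\pi(\phi-n)}{\pi(\phi-n)},
\qquad
\nu_j(f)^2:=R_j^{d-p}\sum_{n\in\mathcal N_j}|f_n|^2.
\end{align*}
Let $\tilde L_j$ and $\tilde\nu_j$ be the analogous objects on the Fourier side. Polar coordinates, the orthonormality of the cardinal sines, and Sobolev's inequality on radial intervals of length $\approx1/r_j$ give
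\begin{align}\label{eq_nu}
\norm{L_jf}\lesssim\nu_j(f),\qquad\tilde\nu_k(f)\lesssim\norm{(1+|x|/R_k)f}.
\end{align}

We can write $L_jf=\int_{-1/2}^{1/2}m(t)\,\eta_j\,e^{2\pi it\phi}\,dt$, with $\int|m|^2=\sum_{n\in\mathcal N_j}|f_n|^2$. On the support of $\eta_j$ we have $|t\nabla\phi|\leq\kappa r_{j+2}=\kappa^{1/p}r_j$. Let $|\xi|\geq r_j$ and substitute $x=R_jy$. The phase $t\phi(x)-x\cdot\xi$ then has $y$-gradient of size $\approx R_j|\xi|$ and higher derivatives $O(R_j|\xi|)$. Integration by parts yields
\begin{align}\label{eq_phase}
|\widehat{L_jf}(\xi)|\leq C_N|\xi|^{-N}\nu_j(f),\qquad(|\xi|\geq r_j).
\end{align}
By Eqs.~\eqref{eq_nu} and \eqref{eq_phase},
\begin{align*}
\tilde\nu_k(L_jf)\leq C\gamma^{j-k}\nu_j(f)\quad(k<j),\qquad
\tilde\nu_k(L_jf)\leq C_N\gamma^{-Nk}\nu_j(f)\quad(k\geq j).
\end{align*}

Let $L:=\sum_{j\geq J}L_j$ and $[f]_s:=\sum_{j\geq J}\gamma^{js}\nu_j(f)$. Define $\tilde L$ and $[f]'_s$ likewise from $\tilde L_j$ and $\tilde\nu_j$. For $s\geq2$ we obtain, with constants independent of $J$,
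\begin{align*}
\norm{Lf}_s\leq C_s[f]_s,\qquad[Lf]'_s\leq C\gamma^{-s}[f]_s+C_s\gamma^{-J}[f]_0,
\end{align*}
and the symmetric estimates for $\tilde L$. Fix $s_1\geq2$ with $C\gamma^{-s_1}\leq1/4$, and let $J$ be so large that $C_{s_1}\gamma^{-J}\leq1/4$. Let $g$ be a radial Gaussian. The induction that gave Eq.~\eqref{eq_iter} shows that
\begin{align*}
f:=g-(Lg+\tilde Lg)+(\tilde LLg+L\tilde Lg)-(L\tilde LLg+\tilde LL\tilde Lg)+\cdots
\end{align*}
converges absolutely in every $\Hs_s$. It also gives $\norm{f-g}\lesssim[g]_{s_1}+[g]'_{s_1}$, which tends to $0$ as $J\to\infty$. So $f\neq0$ for large $J$.

The terms of the series can be grouped in pairs $\pm(u-Lu)$, and each pair vanishes on $\Sigma_p\setminus B_{R_{J+1}}$. They can also be grouped in pairs $\pm(u-\tilde Lu)$, whose Fourier transforms vanish on $\Sigma_q\setminus B_{r_{J+1}}$.
\end{proof}

\subsection{The threshold for deformed lattices}

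\begin{theo}\label{th_adve}
Let $d\geq2$ and let $\Lambda_\delta$, $M_\delta$ be the sets in Eq.~\eqref{eq_adve}.
\begin{itemize}
\item[(a)] If $\delta<1/\sqrt2$, then all the conclusions of Theorem \ref{th_main} hold.
\item[(b)] If $\delta\geq1/\sqrt2$, then there is no $s>0$ for which $\norm{f}_s$ and $\norm{\An f}_{h_s}$ are equivalent on $\Sch$.
\end{itemize}
\end{theo}

\begin{proof}
Let $\kappa:=1/(2\delta^2)$. Dilating $\Lambda_\delta$ by $\delta^{2/p-1}$ and $M_\delta$ by the inverse factor, we get
\begin{align*}
\Lambda=\{x:2\kappa\sigma_p(x)\in\Z^d\},\qquad M=\{\xi:2\kappa\sigma_q(\xi)\in\Z^d\}.
\end{align*}
By Lemma \ref{lem_radius}(d), the pair is separated and both balayage radii are at least $\kappa$. This proves (a).

For (b), let $\kappa\leq1$ and suppose that the norms are equivalent for some $s$. We fix this $s$ and allow constants to depend on it. The functions
\begin{align*}
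\Phi(x):=2\kappa|x|^{p-1}x_2,\qquad\Psi(\xi):=2\kappa|\xi|^{q-1}\xi_1
\end{align*}
take integer values on $\Lambda$ and $M$ respectively. We make them smooth by modifying them near $0$, keeping this property.

Let $a,b$ be non-zero real numbers and let $e_1,e_2$ be the first two coordinate vectors. For a parameter $t\to\infty$, put $x_t:=t^{1/p}ae_1$, $\xi_t:=t^{1/q}be_2$ and $\ell:=t^{1/p-1/2}$. A \emph{packet at $(a,b)$} is a family
\begin{align*}
f_t(x)=e^{2\pi i\xi_t\cdot x}\,\ell^{-d/2}u_t((x-x_t)/\ell),
\end{align*}
where $\{u_t\}$ is bounded in $\Sch$ and $\norm{u_t}=1$. Its Fourier transform has the same form, with center $\xi_t$ and width $t^{1/q-1/2}$. Hence
\begin{align*}
t^{-2s}\norm{f_t}_s^2\longrightarrow|a|^{2ps}+|b|^{2qs},
\end{align*}
and packets at different points are asymptotically orthogonal in $\Hs_s$.

Each derivative of $y\mapsto\Phi(x_t+\ell y)-\Phi(x_t)-\ell\nabla\Phi(x_t)\cdot y$ is bounded by a polynomial in $|y|$, uniformly in $t$. Indeed, those of order at least two are $O(1)$ if $|\ell y|\leq|x_t|/2$, and otherwise $t\lesssim|y|^2$. Since $\nabla\Phi(x_t)=2\kappa|a|^{p-1}t^{1/q}e_2$, multiplication by $-e^{2\pi ik\Phi}$, $k\in\Z$, maps packets to packets. So does the Fourier multiplier $-e^{-2\pi ik\Psi}$. The base points move, respectively, by
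\begin{align*}
(a,b)\mapsto(a,\,b+2\kappa k|a|^{p-1}),\qquad(a,b)\mapsto(a+2\kappa k|b|^{q-1},\,b).
\end{align*}
We call these \emph{vertical} and \emph{horizontal} steps.

Consider a chain $z_0,\dots,z_n$ of points off the coordinate axes, in which vertical and horizontal steps alternate. Starting from a packet at $z_0$, the above operators produce packets $f^0,\dots,f^n$. For a vertical step, $f^i+f^{i+1}$ vanishes on $\Lambda$. For a horizontal step, its Fourier transform vanishes on $M$. So if $c_0=c_n=0$, the norm equivalence implies
\begin{align}\label{eq_chain}
\Bigl\|\sum_ic_if^i\Bigr\|_s\leq C\Bigl\|\sum_{\rm vertical}(c_i-c_{i+1})f^i\Bigr\|_s+C\Bigl\|\sum_{\rm horizontal}(c_i-c_{i+1})f^i\Bigr\|_s,
\end{align}
where $C$ does not depend on the chain. We divide by $t^s$ and let $t\to\infty$.

Suppose first that $\kappa<1$. Choose $z=(a,b)$ near $(1,1)$, so that $|b|>\kappa|a|^{p-1}$ and $|a|>\kappa|b|^{q-1}$. The steps are countably many area-preserving maps, so we may assume that no sequence of steps takes $z$ to an axis. A vertical step can always achieve $|b|\leq\kappa|a|^{p-1}$, and a horizontal one $|a|\leq\kappa|b|^{q-1}$. Alternating these reductions gives two sequences that start at $z$, one with each type of step. Both tend to $(0,0)$ and never return to $z$. Join long initial pieces of them into a chain and take $c_i=1$ for $0<i<n$. In the limit, the left-hand side of Eq.~\eqref{eq_chain} is at least the contribution of $z$. The right-hand side only involves $z_0$ and $z_{n-1}$, and is arbitrarily small. This is a contradiction.

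Suppose now that $\kappa=1$. Start at $(1,1+\epsilon)$ and alternate the steps
\begin{align*}
b\mapsto b-2\sgn(b)|a|^{p-1},\qquad a\mapsto a-2\sgn(a)|b|^{q-1}.
\end{align*}
For fixed $n$ and small $\epsilon>0$, all the points $z_0,\dots,z_n$ are close to $(\pm1,\pm1)$. If $|b|>|a|^{p-1}$, the vertical step replaces $|b|$ by $2|a|^{p-1}-|b|<|a|^{p-1}$. Then $|a|>|b|^{q-1}$, and the horizontal step behaves in the same way. So $|a|+|b|$ strictly decreases and the points are distinct. With $c_i=\min(i,n-i)$, Eq.~\eqref{eq_chain} gives $n^{3/2}\lesssim n^{1/2}$, which is false for large $n$.
\end{proof}

\section{Possible extensions and open questions}\label{sec_ext}

Theorem \ref{th_adve} concerns stable reconstruction. Adve \cite[Section 1.3]{Ad} expects a critical value of $\delta$ for uniqueness alone. Our result shows that such a value would be at least $1/\sqrt2$, but does not decide whether uniqueness persists beyond that point.

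The index $s_0$ in Theorem \ref{th_main} depends on the balayage constants, and we have not tried to minimize it. On the line, under Eq.~\eqref{eq_kns}, the norm equivalence is known for all $s\geq1/\min(p,q)$ \cite{KNS}. We have also treated only power laws. It would be interesting to adapt the method to the strongly asymmetric pairs of \cite{Ly1}.

Finally, the finite-rank map $F$ comes from a compactness argument. A quantitative form of Theorem \ref{th_uni} would be needed to obtain effective bounds on the functions $a_\lambda$ and $b_\mu$.

\end{document}
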